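\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}\newcommand{\HH}{\mathbb H}\newcommand{\wt}{\widetilde}
\newcommand{\In}{\mathrm{in}}\newcommand{\Out}{\mathrm{out}}
\DeclareMathOperator{\sign}{sign}
\newtheorem{maintheorem}{Theorem}\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}\newtheorem*{question}{Question}

\title{Closed hyperbolic 3-manifolds virtually carry quasigeodesic Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed hyperbolic 3-manifold has finite covers carrying arbitrarily many Anosov flows which are not $\RR$-covered, and hence are quasigeodesic. The flows come from an almost closed 1-form, on a cover assembled from copies of a single block. We deduce the existence of fiberwise Anosov flows over non-algebraic Anosov flows.
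\end{abstract}

\section*{Introduction}

Anosov flows in dimension 3 are sorted by the shape of their orbit space. By work of Barbot and Fenley \cite{Ba1,Fe1}, an $\RR$-covered flow is either a suspension or skewed. Marty \cite{Ma} proved that the skewed flows are, up to orbit equivalence, the Reeb-Anosov flows. The flows which are not $\RR$-covered have no such description. On a closed hyperbolic manifold they are the ones which reflect the geometry: Fenley \cite{Fe3} proved that an Anosov flow is not $\RR$-covered if and only if its orbits lift to quasigeodesics of $\HH^3$.

Flows of this kind were constructed on hyperbolic manifolds by Bonatti and Iakovoglou \cite{BI}. B\'eguin, Bonatti, Ma and Yu \cite{BBMY} recently found Anosov flows on many fibered hyperbolic manifolds. In these constructions the manifold is the outcome of a surgery, and its commensurability class cannot be prescribed. We show that quasigeodesic Anosov flows exist in every commensurability class.

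\begin{maintheorem}\label{A}
Let $M$ be a closed hyperbolic 3-manifold and $n\geq1$. Some finite cover of $M$ carries $n$ smooth Anosov flows which are not $\RR$-covered, hence are quasigeodesic, and no two of which are orbit equivalent.
\end{maintheorem}

The quasigeodesic property has a consequence in higher dimension. A \emph{fiberwise Anosov flow} is a flow on a torus bundle which covers a flow on the base, and which acts on the fibers by uniformly hyperbolic affine maps. The classical examples over 3-manifolds cover suspensions and geodesic flows, and the search for other bases goes back to \cite{BBGR}. Skewed flows on hyperbolic manifolds cannot serve as bases. Zhang \cite{Zh} suggested using other Anosov flows on arithmetic manifolds, and Theorem~\ref{A} provides them.

\begin{maintheorem}\label{B}
Let $M$ be a closed arithmetic hyperbolic 3-manifold whose invariant trace field is imaginary quadratic. Some $\mathbb T^8$-bundle over a finite cover of $M$ carries an Anosov flow which is fiberwise Anosov over a non $\RR$-covered Anosov flow.
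\end{maintheorem}

\paragraph{Strategy.}
Take a plane field with a negatively curved connection, and a unit section which turns quickly along the kernel $R$ of the curvature form. As for a geodesic flow, the section determines an Anosov flow. Turning quickly means that the connection form $\theta$ is very large while $d\theta$ is bounded, so $\theta$ is close to a multiple of a closed form. A fibration, of class $t$, gives a local model. It gives no global one, since the Euler class has to vanish. We therefore need a cover with regions modeled on $t$, regions modeled on $-t$, and controlled transitions.

The transitions come from a one-parameter version of Agol's fibering theorem. A \emph{saddle form} is a closed 1-form with rational periods whose zero set is a link, with two further properties. Each component of the link, called a \emph{core}, has a \emph{tube} $D^2\times\RR/\ZZ$ with coordinates $(x,y,\tau)$ in which the form is $df$, where $f=x^2-y^2$. In the complement of the cores, every leaf has negative Euler characteristic.

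\begin{maintheorem}\label{C}
Let $M$ be a closed oriented hyperbolic 3-manifold, $t$ a fibered class, $\beta_0$ a rational class and $\epsilon>0$. There are a finite cover and a rational class $\beta$ on it, with $\beta-\beta_0$ represented by a form of norm less than $\epsilon$, such that $\beta+st$ lies in a fibered cone except for finitely many rational $s$. For each exceptional $s$ it is represented by a saddle form, and $t$ is non-zero on every core.
\end{maintheorem}

Theorem~\ref{C} is proved in Section~\ref{walls}. In Section~\ref{loops} we deduce the following statement.

\begin{maintheorem}\label{D}
Given finitely many essential closed curves in a closed hyperbolic 3-manifold, some finite cover has a fibered class which vanishes on every component of their preimage.
\end{maintheorem}

We apply Theorem~\ref{D} to the cores. In Section~\ref{block} we perturb the resulting fiber into a surface whose complement has a finite cover with very flexible cohomology. In Section~\ref{assembly} we glue many copies of that cover and obtain $\theta$.

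At that stage $\theta$ is positive along $R$. In the language of \cite{Ma}, the curvature is Reeb-like. We then move $\theta$ by a closed form until its period on one core drops to zero. The section still determines an Anosov flow, but near that core the flow has Birkhoff annuli in adjacent quadrants. So it is not $\RR$-covered.

The Anosov criterion that we use is due to Hozoori \cite{Ho}, and related twisting constructions appear in \cite{PS,BST}. The proof of Theorem~\ref{C} extends the argument of \cite{Ag1,FK}, and our gluing equations are in the spirit of \cite{Ag2}. We obtain no bound on the degree of the cover, and the method does not treat cusped pieces.

\begin{question}
Does every closed aspherical 3-manifold whose fundamental group has exponential growth virtually carry an Anosov flow?
\end{question}

\tableofcontents

\section{Preliminary}

After passing to a cover, $M$ is oriented. We write $\Gamma=\pi_1(M)$. An \emph{elevation} of a curve or of a submanifold is a component of its preimage in a cover. Classes and forms keep their names when pulled back.

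\subsection{Anosov flows}

\begin{lemma}[Hozoori \cite{Ho}]\label{criterion}
Let $\alpha,\eta$ be 1-forms on a closed 3-manifold with $\alpha\wedge d\alpha>0$, $\eta\wedge d\eta<0$ and $\eta\wedge d\alpha=0$. Any vector field $X$ spanning $\ker\alpha\cap\ker\eta$ is Anosov.
\end{lemma}

\begin{proof}
The form $\eta$ vanishes on the Reeb field $R$ of $\alpha$, so $\iota_Xd\alpha=p\eta$ and $\iota_Xd\eta=q\alpha+r\eta$ for some functions $p,q,r$. Take $Y\in\ker\alpha$ with $\eta(Y)=1$. On $(R,X,Y)$ the two volume forms take the values $p$ and $-q$. Up to reversing $X$, we thus have $p,q>0$. For a vector $v$ carried by the flow, $A=\alpha(v)$ and $B=\eta(v)$ satisfy
\begin{equation}\label{cocycle}
A'=pB,\qquad B'=qA+rB.
\end{equation}
The time one map sends the cone $AB\geq0$ strictly inside itself. On its image $A$ and $B$ are comparable, so they grow exponentially. The same holds for the cone $AB\leq0$ in negative time. So the flow is hyperbolic on $TM/\RR X$, hence Anosov.
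\end{proof}

A \emph{Birkhoff annulus} is an annulus bounded by periodic orbits, with interior transverse to the flow. If it leaves an orbit $\gamma$ through one of the four quadrants cut out by the weak leaves of $\gamma$, then in the orbit space $\gamma$ is the corner of a lozenge lying in that quadrant \cite{Ba2}. An $\RR$-covered flow has no lozenges in two adjacent quadrants of a point \cite{Ba1,Fe1}.

For an Anosov flow $\phi$, let $\nu(\phi)$ be the supremum of the number of fixed points in the orbit space of a non-trivial deck transformation. It is invariant under orbit equivalence and under finite covers. It is finite when $\phi$ is quasigeodesic. Indeed the orbits are then uniformly quasigeodesic \cite{Ca}, so those fixed by one element all meet a ball of fixed radius, and no two of them cross a common product box.

\subsection{Finite covers}

The group $\Gamma$ is virtually special \cite{Ag2}. The first two facts below hold in every virtually special hyperbolic group.
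\begin{enumerate}
\item[(F1)] Quasiconvex subgroups are separable virtual retracts \cite{HW} and have finite height \cite{GMRS}. Products of quasiconvex subgroups are separable \cite{Mi}, and profinite closure commutes with their intersections \cite{WZ}. Consequently, finitely many cosets of quasiconvex subgroups with empty intersection have empty intersection in some finite quotient.
\item[(F2)] Let $(P_i)$ be a finite malnormal family of quasiconvex subgroups. There are finite index subgroups $\dot P_i<P_i$ with the following property. If $N_i\subset\dot P_i$ is normal in $P_i$ and $P_i/N_i$ is virtually cyclic, then the quotient by all the $N_i$ is hyperbolic and virtually special, and each $P_i/N_i$ embeds in it \cite{Wi,AGM}.
\item[(F3)] A finitely generated subgroup of $\Gamma$ in the kernel of a non-zero, non-fibered rational class is quasiconvex, by tameness and the covering theorem (see \cite{AFW}).
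\item[(F4)] If quasiconvex subgroups of $\Gamma$ have disjoint limit sets, then deep enough finite index subgroups of them generate their free product. Its normal forms are uniformly quasigeodesic \cite{Gi}.
\end{enumerate}

\begin{lemma}\label{sep}
Let $H_1,\dots,H_r<\Gamma$ be quasiconvex, and let $\delta_1,\dots,\delta_k$ be essential curves, no power of which is conjugate into an $H_i$. Some finite cover has a class which vanishes on every elevation of every $H_i$, and on no elevation of any $\delta_j$.
\end{lemma}

\begin{proof}
The axis of $\delta_j$ has bounded overlap with the translates of the convex hulls of the $H_i$. By (F4), we may therefore replace the $H_i$ by one free product $H$ of conjugates of deep subgroups. By \cite[Theorem 1.6]{Sh}, a finite index normal subgroup retracts onto its intersection with $\langle\delta_j\rangle$ by a map killing all elevations of $H$. Take a generic combination of all conjugates of the resulting classes in a common regular cover.
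\end{proof}

\subsection{Fibered classes}

The classes represented by non-singular closed forms fill some top-dimensional open cones of the Thurston norm, the \emph{fibered cones} \cite{Th}. Their rational points are the fibered classes. Each cone has a pseudo-Anosov suspension flow, and consists of the classes positive on all its closed orbits \cite{Fr}. These orbits span $H_1(M;\RR)$, and all orbits are uniformly quasigeodesic. Cohomologous non-singular closed forms are isotopic \cite{LB}.

By Agol's theorem \cite{Ag1}, every non-zero rational class lies, in some finite cover, in the closure of a fibered cone. Moreover, after passing to a finite cover there is a tower $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ of normal subgroups of 2-power index such that
\begin{equation}\label{rfrs}
\bigcap_i\Gamma_i=1,\qquad \ker\big(\Gamma_i\to H_1(\Gamma_i;\QQ)\big)\subset\Gamma_{i+1}.
\end{equation}
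It is the reflection tower of \cite[Section 2]{Ag1}.

\section{Loops of closed forms}\label{loops}

\subsection{The loop and its connections}\label{loopdef}

Take $\beta,t$ as in Theorem~\ref{C}, and rename the cover $M$. Let $L$ be the union of all cores. By general position it is a link, with disjoint tubes $V_\delta$. It is not empty, since $t$ and $-t$ lie in different cones. Orient each core by $t(\delta)>0$.

Take $S$ so large that $St\pm\beta$ lie in the cone of $t$. Parametrize the parallelogram with vertices $\pm\beta\pm St$ as $a_h$, for $h\in\RR/2\pi\ZZ$, with $a_{h+\pi}=-a_h$. The parameters where $a_h$ lies in no fibered cone are the \emph{walls}. For each core $\delta$, the function $a_h(\delta)$ vanishes exactly at two opposite walls, the walls of $\delta$.

There is a piecewise smooth loop of closed forms $\omega_h\in a_h$, with $\omega_{h+\pi}=-\omega_h$, which are saddle forms at the walls and are non-singular elsewhere, and such that near a wall of $\delta$
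\[\omega_h=\pm df+a_h(\delta)\,d\tau\quad\text{on }V_\delta.\]
Indeed, near a wall we add to the saddle form small multiples of a representative of $t$ equal to $t(\delta)d\tau$ on the tubes. Inside a fibered cone, any two non-singular forms are joined by non-singular forms over a given path of classes, by \cite{Fr,LB}.

Let $\xi$ be an oriented Euclidean plane field, $J$ its quarter turn and $\nabla$ a metric connection. A unit section $e$ has a connection form $\theta$, defined by $\nabla e=\theta\otimes Je$. We call $\Omega=d\theta$ the \emph{curvature}. With this sign, its integral over a closed leaf $F$ is $-2\pi\chi(F)$.

\paragraph{The model in a tube.}
Let $\rho\geq0$ be a bump function on $D^2$, of integral $2\pi$, equal to a constant $\rho_0>0$ on a small disc. Call $V^0$ the part of the tube over that disc. Put
\[\Omega_\pm=d(2xy)\wedge d\tau\pm\rho\,dx\wedge dy.\]
Then $(df+c\,d\tau)\wedge\Omega_\pm=(|\nabla f|^2\pm c\rho)\,dx\wedge dy\wedge d\tau$. The kernel of $\Omega_+$ is spanned by
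\[R=\rho\,\partial_\tau+2x\,\partial_x-2y\,\partial_y.\]
Choose a $\tau$-invariant plane field transverse to $R$, horizontal on $V^0$ and equal to $\ker df$ near the boundary. Choose a $\tau$-invariant unit section $e_0$ equal to $\partial_x$ on $V^0$. Modulo $R$, the vector $\rho\,\partial_\tau$ equals $-\nabla f$, which has index $-1$. So $\partial_\tau$ turns by $-2\pi$ with respect to $e_0$ along a meridian.

Since $\int\rho=2\pi$, there is thus a connection of curvature $\Omega_+$ for which $\partial_\tau$ has connection form $2xy\,d\tau$ near the boundary, and $e_0$ has connection form
\[\theta_0=2xy\,d\tau+\rho_0x\,dy\quad\text{on }V^0.\]
This is the \emph{positive model}. The \emph{negative model}, of curvature $\Omega_-$, is its image by $(x,y,\tau)\mapsto(x,-y,-\tau)$. The two models agree near the boundary. At the opposite wall we use their images by a quarter turn, which changes $f$ into $-f$.

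\begin{lemma}\label{connections}
There is a family $(\xi_h,\nabla_h)$, with curvature $\Omega_h$ positive on $\xi_h$, such that:
\begin{enumerate}
\item $\omega_h\wedge\Omega_h>0$, except on the cores at their walls;
\item adding $\pi$ to $h$ only reverses the orientation of $\xi_h$;
\item near a wall the family is independent of $h$, except in the tubes of that wall, where it is the model of sign $\sign a_h(\delta)$;
\item apart from these jumps, the family is piecewise smooth in $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a wall, take $\xi=\ker\omega_h$ outside the tubes, and take the tubes thin, of the form $\{|f|,|2xy|\leq\epsilon\}$. A leaf $F$ of the complement of the tubes is compact, with $\chi(F)<0$. The model prescribes the connection near $\partial F$, and the total curvature of any extension is close to $-2\pi\chi(F)>0$. So some extension has positive curvature on $F$. Extend it to the nearby leaves, and patch these connections with a partition of unity which is constant along the leaves. The leafwise curvature stays positive. Fill in the tubes with the models. By the formula above, the first point holds for $h$ near the wall.

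Now let $\omega_h$ be non-singular. Every foliation cycle of $\ker\omega_h$ is dual to a positive multiple of $a_h$, and the Euler class is negative on it. By Sullivan's theorem \cite{Su}, $\ker\omega_h$ has a connection with positive curvature. Such connections form a convex set, and positivity is open in $h$, so they can be chosen smoothly in $h$. To join them to the models, deform the plane field to $\ker\omega_h$ through planes transverse to $\ker\Omega_h$, and use convexity again. Do this on half of the loop, and extend by the second point.
\end{proof}

\subsection{Fibered classes vanishing on given curves}

\begin{lemma}\label{span}
Take finitely many curves which are non-zero in $H_1(M;\QQ)$. In some finite cover, $H^1$ is spanned by non-fibered rational classes which vanish on no elevation of these curves.
\end{lemma}

\begin{proof}
By Lemma~\ref{sep}, there is a fibered cover in which the elevations span a subspace of $H_1$ of codimension at least two. The dual of a fibered cone spans $H_1$, so it has two extremal rays outside that subspace. Take generic classes in the two corresponding facets of the fibered cone.
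\end{proof}

By (F3), the norm-minimizing surfaces for these classes are quasiconvex. No power of an elevation of the curves is homotopic into them.

\begin{lemma}\label{one}
If $\delta$ is non-zero in $H_1(M;\QQ)$, some fibered class on a finite cover vanishes on one elevation of $\delta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{span}, we may assume that there is an embedded quasiconvex surface with a lift $\wt Y$ separating the ends of $\wt\delta$. By double coset separability, pass to a cover in which the only translates of $\wt Y$ meeting $\wt\delta$ are translates by powers of $\delta$. In any further cover, $\delta$ then crosses positively the elevations of $\wt Y$ and of $\delta^k\wt Y$.

Take $k$ large. By (F4) and (F1), some finite index subgroup retracts onto the free product of two surface groups, of finite index in the stabilizers of $\wt Y$ and $\delta^k\wt Y$. Let $y_1,y_2$ be the classes dual to these two surfaces. The Gromov norm is additive on free products and is twice the Thurston norm \cite{Ga}, so $\|y_1-y_2\|=\|y_1\|+\|y_2\|$.

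In a further cover $y_1-y_2$ lies in the closure of a fibered cone, which must then contain $y_1$ and $-y_2$. An elevation of $\delta$ takes both signs on that cone, so it vanishes on one of its rational points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
By Lemma~\ref{sep}, we may assume that the curves are non-zero in rational homology. Apply Lemma~\ref{one}, pass to a regular cover and replace the curves by their elevations. Each curve $\delta$ now has its own fibered class $z_\delta$ vanishing on it. Suppose that in some cover a fibered class $t$ vanishes on all elevations of a subset $\mathcal A$ of the curves. We show how to add one more curve $\delta$.

Apply Theorem~\ref{C} to $t$ and $\beta_0=z_\delta$. We claim that no core has a power conjugate to a power of an elevation of $\mathcal A\cup\{\delta\}$. Since $t$ is non-zero on the cores, that elevation would be an elevation $\delta'$ of $\delta$ with $t(\delta')\neq0$. The wall of the core would then be at $s=-\beta(\delta')/t(\delta')=O(\epsilon)$. But for $\epsilon$ small this class is fibered, as $z_\delta$ is.

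By Lemma~\ref{span}, in a further cover we can write
\[\omega_h=\sum_ic_i(h)\,\upsilon_i+dG_h,\]
with $c_i$ and $G$ smooth in $h$ after reparametrization, and odd under $h\mapsto h+\pi$. Here $\upsilon_i$ is a closed form supported in a collar of a quasiconvex surface $Y_i$, into which no power of an elevation of $\mathcal A\cup\{\delta\}$ is homotopic. By Lemma~\ref{sep}, in another cover a primitive class $y$ vanishes on all elevations of the $Y_i$ and of the cores, and on no elevation of $\mathcal A\cup\{\delta\}$.

Let $n$ be large and divisible by the values of $y$ on these curves. Consider the $2n$-fold cyclic cover given by $y$, and its deck involution $\sigma$. It has a map $h$ to $\RR/2\pi\ZZ$ with $dh=O(1/n)$ and $h\circ\sigma=h+\pi$. The elevations of the $Y_i$ and of the tubes have bounded diameter. Give each elevation $Y$ of $Y_i$ a rational weight $c_Y$ within $O(1/n)$ of $c_i\circ h$, generic subject to $c_{\sigma Y}=-c_Y$. The form
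\[\omega=\sum_Yc_Y\upsilon_Y+d\big(G_{h(\cdot)}(\cdot)\big)=\omega_{h(\cdot)}+O(1/n)\]
is closed and satisfies $\sigma^*\omega=-\omega$. Each elevation of $\mathcal A\cup\{\delta\}$ is preserved by $\sigma$, so $[\omega]$ vanishes on it.

The form $\omega$ can vanish only in the tubes on which $h$ is near one of their walls. There we add an exact form of size $O(1/n)$, to obtain $\pm df+c\,d\tau$ near the core. The number $c$ is a non-zero linear function of the nearby weights, so $c\neq0$ by genericity. Hence $[\omega]$ is fibered.
\end{proof}

\section{A block with flexible boundary}\label{block}

\subsection{An acylindrical homology product}

\begin{proposition}\label{surface}
Let $L\subset M$ be a link with essential components, on each of which a fibered class $z_0$ vanishes. Some finite cover contains a connected incompressible surface $Z$, whose complement $U$ is connected with two boundary components $Z^-$ and $Z^+$, such that:
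\begin{enumerate}
\item $H_*(U,Z^\pm;\QQ)=0$;
\item $\{\pi_1Z^-,\pi_1Z^+\}$ is a malnormal family of quasiconvex subgroups of $\pi_1U$;
\item every elevation of $L$ is homotopic into $U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi$ be the suspension flow of $z_0$, parametrized so that $z_0$ measures time. We look for a class which vanishes on a horseshoe of $\psi$ and is positive on the other closed orbits.

\emph{The horseshoe.} By Lemma~\ref{sep}, we may assume that the classes vanishing on $L$ form a space of dimension at least two. It contains a non-zero rational class $y$ on the boundary of the fibered cone. Represent $y$ by a surface disjoint from $L$, possibly compressible. Take a regular closed orbit on which $y\neq0$. A lift of it crosses, with algebraic intersection one, a suitably cooriented lift $\wt Y$ of a component of the surface. The stabilizer $H_Y$ of $\wt Y$ is quasiconvex by (F3).

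Take a lift of a second closed orbit, so close to the first that it crosses $\wt Y$ in the same way and lies in the same non-singular rectangle of the orbit space. Let $g_1,g_2$ be high powers of the two corresponding elements, with $z_0(g_1)=z_0(g_2)=p>0$. They generate a Schottky group $H$, and the positive words in $g_1,g_2$ code a horseshoe $\Lambda$ with two branches.

An orbit at bounded distance from the convex hull of $H$ follows a reduced word. This word has no negative letter, because $z_0$ increases along the orbit. So the orbit lies in $\Lambda$.

\emph{The class.} For a deep subgroup $H'_Y<H_Y$, (F4) applies to $H'=H*H'_Y$. So there is an $H$-cocompact neighborhood $C$ of the lift of $\Lambda$, independent of $H'_Y$, such that every orbit segment joining two $H'$-translates of $\wt Y$ meets $H'C$. Let $D$ be large. Take $H'_Y$ deep, and then by separability a finite index subgroup $N\supset H'$, so that:
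\begin{itemize}
\item an orbit needs time at least $D$ to pass between distinct $N$-translates of $C$;
\item the $N$-translates of $\wt Y$ within distance $D$ of $C$ are $H$-translates;
\item an orbit segment of duration at most $D$ which avoids $NC$ meets at most one $N$-translate of $\wt Y$.
\end{itemize}
Define $\varphi$ on $\HH^3$ as a primitive of $z_0$, minus $p$ times the algebraic number of $N$-translates of $\wt Y$ crossed from a base point. Then $\varphi\circ g=\varphi+z(g)$ for $g\in N$, where $z$ is a class on $N$. It vanishes on the elevations of $L$. It also vanishes on $H$, since the axis of $g_i$ crosses one translate of $\wt Y$ per period. So $\varphi$ is bounded on $C$, independently of $D$. Along an orbit segment of duration $\ell$ avoiding $NC$,
\begin{equation}\label{progress}
\varphi\text{ increases by at least }\ell-p(1+\ell/D)\geq\ell/2-p.
\end{equation}
Hence $\varphi$ tends to $+\infty$ along every forward orbit which does not stay near a single translate of $C$, and similarly in the past. So $z$ is positive on all closed orbits of the cover outside one copy of $\Lambda$.

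\emph{The surface.} By Mosher's transverse surface theorem \cite{Mo}, a multiple of $z$ is dual to a surface $Z$ transverse to $\psi$. That theorem blows up only the singular orbits on which $z$ vanishes, and there are none. The surface is incompressible, and by \eqref{progress} the orbits avoiding it are those of $\Lambda$.

The components of its complement which avoid $\Lambda$ are products. The remaining component $U$, with its exit boundary $Z^+$, is an index pair for $\Lambda$. The Conley homology of a suspended horseshoe with two branches is the kernel and cokernel of multiplication by $1\pm1\pm1$. This number is odd, so $H_*(U,Z^+;\QQ)=0$. By duality the same holds for $Z^-$. In particular $Z^\pm$ are connected, and we discard the parallel copies in $Z$.

\emph{The link.} In the infinite cyclic cover, let $U_k$ be the lifts of $U$ and $\delta$ a lift of a component of $L$. Each orbit through $\delta$ visits an interval of indices $k$. If these intervals have a common point, then $\delta$ slides along the flow into one $U_k$. Otherwise two of them are disjoint. A lift $\wt\delta\subset\HH^3$ then contains a point $x_1$ forward asymptotic to $n_1\wt\Lambda$, and a point $x_2$ backward asymptotic to $n_2\wt\Lambda$, with $z(n_1)<z(n_2)$.

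Since $L$ avoids the translates of $\wt Y$ and $z_0(\delta)=0$, the oscillation of $\varphi$ on $\wt\delta$ is bounded independently of $D$. By \eqref{progress}, each $x_i$ lies within a distance $r$ of $n_iC$, with $r$ independent of $D$. Only finitely many $H$-orbits of lifts of $L$ pass within $r$ of $C$. By double coset separability, we can choose $H'_Y$ and $N$ so that they remain distinct modulo $N$. Then $n_2gn_1^{-1}$ preserves $\wt\delta$ for some $g\in H$. This gives $z(n_1)=z(n_2)$, a contradiction.

\emph{Malnormality.} Suppose that $g\neq1$ preserves two lifts of $Z$ which both enter, or both exit, the same lift of $U$. Their projections $O_1,O_2$ to the orbit space are disjoint. Each is open and connected, and its frontier is a disjoint union of lines in stable and unstable leaves \cite{CLR,Fe2}.

The line $l_1$ of the frontier of $O_1$ which separates $O_1$ from $O_2$ is $g$-invariant. So its leaf contains the unique fixed point $q$ of $g$. Since $z(g)=0$, the point $q$ belongs to a lift of $\Lambda$ and is regular. The set $O_1$ contains one side of $l_1$ near $q$. By invariance it contains half of the transverse leaf through $q$. The same holds for $O_2$, which must contain the other half. But that leaf contains orbits of $\Lambda$ homoclinic to $q$, and these avoid $Z$. This is a contradiction.

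So in the tree dual to $Z$, a segment whose edges are not coherently oriented has trivial stabilizer. By (F3) and finite height, so has every long segment. The second point therefore holds in a cyclic cover of large degree, cut along one lift of $Z$. The other two points persist in that cover.
\end{proof}

\subsection{Classes with boundary values $\pm m$}

\begin{lemma}\label{signs}
Let $Q$ be a virtually special hyperbolic group and $g\in Q$ an element of infinite order. There are a finite index normal subgroup, containing some power $g^n$, and a homomorphism from it to $\QQ$ which takes the values $\pm1$ on all $Q$-conjugates of $g^n$.
\end{lemma}

\begin{proof}
First take distinct primitive immersed cycles $c_1,\dots,c_r$ in a finite graph. For $k$ large, the relators $c_j^k$ define a $C'(1/6)$ group, which is residually finite \cite{Ag2,Wi}. So in some finite cover the elevations of the $c_j$ are long embedded cycles, and two of them meet in at most one short arc.

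Choose two opposite edges in one elevation. Reading these two edges defines a homomorphism to $\ZZ/2*\ZZ/2$. It sends that elevation to a translation of minimal length, and all other elevations to elements of finite order. On a double cover, this gives a class with values $\pm1$ on the lifts of that elevation and $0$ on the others. We rescale and add such classes. For any subset of the $c_j$, we obtain a virtual class equal to $\pm$ the length on their elevations, and to zero on the elevations of the other $c_j$.

Now let $Q'$ be a normal finite index subgroup of $Q$ which is special, and assume that $g\in Q'$. Up to inversion, the conjugates of $g$ fall into finitely many $Q'$-conjugacy classes $g_1,\dots,g_r$. They have the same stable length, so no two have conjugate powers. It is enough to find, for each $i$, a virtual class with constant non-zero absolute value on the $Q'$-conjugates of a power of $g_i$, and vanishing on those of the other $g_j$.

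The element $g_i$ is hyperbolic on the tree $\mathcal T$ dual to some hyperplane. By finite height, long segments of $\mathcal T$ have trivial stabilizers. So no element of $Q'$ sends a long segment of the axis of $g_i$ into the axis of $g_j$, for $j\neq i$.

The elements sending one given edge to another form a coset of a quasiconvex subgroup. By (F1), there is therefore a finite index normal subgroup $Q''<Q'$ such that, in the graph $\mathcal T/Q''$, no elevation of $g_j$ runs along the same primitive cycle as an elevation of $g_i$. The first part of the proof concludes.
\end{proof}

Apply Theorem~\ref{D} and Proposition~\ref{surface} to the link of Section~\ref{loopdef}, and rename the cover $M$ and the preimage $L$. A component of $L$ is \emph{peripheral} if it is homotopic into $Z$, and \emph{interior} otherwise. We regard the interior ones as curves in $U$. Put $E=H^1(Z;\QQ)$.

\begin{proposition}\label{flex}
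Let $m_1,\dots,m_q\in E$. There is a finite cover $U'\to U$, whose boundary components are all the same regular cover of $Z$, with classes $\zeta_i^-$ and $\zeta_i^+$ as follows. The class $\zeta_i^\pm$ restricts to $m_i$ or $-m_i$ on each component over $Z^\pm$. It vanishes on the components over $Z^\mp$ and on the elevations of the interior curves.
\end{proposition}

\begin{proof}
The two boundary groups, together with the maximal cyclic groups of the interior curves, form a malnormal family in $\pi_1U$. Apply (F2), with kernel $\dot P\cap\ker m_i$ for $P=\pi_1Z^\pm$, and with finite index kernels for the other groups. The image of $P$ is virtually cyclic, so every virtual class on the quotient restricts to a multiple of $m_i$ on each elevation of $P$. Lemma~\ref{signs} makes these multiples $\pm1$.

By separability, some regular cover of $M$ induces on $U$ a cover of all the covers so obtained.
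\end{proof}

\section{Assembling the cover}\label{assembly}

Extending a class from $Z^-$ to $U$ and restricting it to $Z^+$ defines $T\in GL(E)$. It fixes the restrictions of classes on $M$.

Let $\varsigma_\delta=\rho\,dx\wedge dy$ on the tube $V_\delta$. View the family of Lemma~\ref{connections} as a connection over $M\times\RR/2\pi\ZZ$, with curvature $\widehat\Omega$. The form $\widehat\Omega-\sum_\delta\sign a_h(\delta)\,\varsigma_\delta$ has no jumps at the walls and is closed. It is odd under $h\mapsto h+\pi$, a map homotopic to the identity. So it is exact:
\begin{equation}\label{exact}
\widehat\Omega=d\mu+\sum_\delta\sign a_h(\delta)\,\varsigma_\delta.
\end{equation}
In particular $\int_Z\Omega_h=0$, whereas $\int_M\omega_h\wedge\Omega_h>0$. So the plane spanned by $\beta$ and $t$ does not contain the dual of $Z$, and it injects into $E$.

Rescale $t$ so that the walls on the line $\beta+st$ are at integers, and take $S\in\ZZ+\frac12$. Let $\kappa$ be the inverse of a large odd integer. The \emph{sites} are the points of the parallelogram of the form $\pm\beta+st$ with $s\in\kappa(\ZZ+\frac12)$, or $r\beta\pm St$ with $r\in\kappa\ZZ$. There is $\vartheta>0$, independent of $\kappa$, such that the balls of radius $\vartheta\kappa$ around the sites are disjoint, and each core has a constant non-zero sign on each ball. Here a class of $E$ is evaluated on an interior core through its extension from $Z^-$.

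Each interior core $\delta$ is homologous in $U$ to a rational cycle on $Z^+$, and each peripheral core is homotopic to a cycle on $Z$. Let $w_\delta\in E$ be the class for which $d\chi\wedge w_\delta$ is dual to that cycle, where $\chi$ increases from $0$ to $1$ across a collar of $Z$. For a site $v$, put
\[a(v)=\sum_{\delta\text{ interior}}\sign v(\delta)\,w_\delta,\qquad b(v)=\sum_{\delta\text{ peripheral}}\sign v(\delta)\,w_\delta.\]
These functions are odd, and their values lie in a finite set independent of $\kappa$.

\subsection{Gluing equations}

\begin{proposition}\label{gas}
There are $m_1,\dots,m_q\in E$ and $C_0$ with the following property. For every $\kappa$ and for arbitrarily large $K$, there is a random variable $(v,u,s^-,s^+)$, with finite support and rational probabilities, where $v$ is a site, $u\in E$ and $s^\pm\in\QQ^q$. Writing
\[\In=u+\sum s^-_im_i,\qquad \Out=Tu+\sum s^+_im_i,\]
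it satisfies:
\begin{enumerate}
\item its law is invariant under changing the sign of any $s_i^\pm$, and $|s_i^\pm|\leq C_0\kappa$;
\item $u$ lies in the ball of $v$, and $\In$ and $\Out$ lie in the balls of $v$ or of its two neighbors;
\item every site occurs as $v$, and as the site of $\In$;
\item if $v'$ is the site of $\Out$, then $\Out+\frac1K(a(v)+b(v'))$ lies in the ball of $v'$ and has the same law as $\In$.
\end{enumerate}
\end{proposition}

\begin{proof}
We view finitely supported measures as elements of the group ring $\QQ[E]$. We write $[x]$ for a Dirac mass, and $\Delta_m=\frac12([m]+[-m])-1$.

Let $W\subset E$ be a finite symmetric spanning set containing all $a(v)+b(v')$. We will fix a large integer $I$ and then a small rational $\lambda>0$, both independent of $\kappa$. Let $n$ be large, and put $K=n/(\lambda\kappa)$. For $w\in W$ put
\[\hat w=\lambda\kappa w,\qquad x_w=[\hat w/n]=[w/K],\qquad \Lambda_w=\sum_{|j|<n}\frac{n-|j|}{n^2}x_w^j,\qquad \Pi=\prod_w\Lambda_w.\]
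Let $\mathcal S_k$ be the set of sums of at most $k$ vectors $\hat w$. Let $\mathcal U$ be the uniform probability on $\mathcal S_I$, and $\mathcal C=\mathcal U\Pi$.

\emph{The basic law.} Choose $v$ uniformly, and $c_1,\dots,c_4$ independently with law $\mathcal C$. Put
\[u=v+c_1+T^{-1}c_2,\qquad \In=u+Tc_3,\qquad \Out=Tu+T^{-1}c_4.\]
Up to normalization, $\In$ and $\Out$ both have the law $\mathcal D\sum_v[v]\mathcal C$, where $\mathcal D=T\mathcal C\cdot T^{-1}\mathcal C$.

Take positive measures $\pi_{v,m}$ with $\sum_m\pi_{v,m}\leq[v]\mathcal C$. We may add to $\In$ a \emph{jump} $\pm m$, with probability $\pi_{v,m}/([v]\mathcal C)$ evaluated at $v+c_1$. This adds $\mathcal D\sum\pi_{v,m}\Delta_m$ to its law. Independently, we may do the same for $\Out$, using $c_2$. We omit the common factor $\mathcal D$. The \emph{defect} is the law of the shifted $\Out$ minus the law of $\In$, and we must cancel it.

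\emph{Short jumps.} Call a measure \emph{negligible} if it is a sum $\sum\pi_{v,m}\Delta_m$, where the $\pi_{v,m}$ are signed measures with
\[\sum_m|\pi_{v,m}|\leq O(1/n)\sum_{y\in\mathcal S_{I-2}}[v+y]\,\Pi,\]
and the vectors $m$ have size $O(\lambda\kappa)$ and lie on finitely many fixed lines. We write $\equiv$ for equality modulo negligible measures.

The measure $\sum_{|i|\leq2}[i\hat w]\Lambda_w$ has mass $1/n$ at each $x_w^j$ with $|j|\leq2n$. So it dominates $x_w^{\pm1}\Lambda_w$ and $n|(x_w-1)\Lambda_w|$. For $n$ large, a negligible defect can therefore be cancelled by jumps which stay in one ball. We use the positive parts of the $\pi_{v,m}$ for $\In$. We use the negative parts, translated by $-(a(v)+b(v))/K$, for $\Out$.

With $x=x_w$, we have the identities
\[\Big(x-1-\frac{x-x^{-1}}2\Big)\Lambda_w=\frac{\Delta_{\hat w}}{n^2},\qquad \frac{x^n-x^{-n}}{2n}=\frac{x-x^{-1}}2\Big(1+\frac1n\sum_j\Delta_{j\hat w/n}\Big),\]
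where $j=1-n,3-n,\dots,n-1$. Also $\mathcal U-1$ is an average of measures $\Delta_y$. It follows that, for $p\in v+\mathcal S_2$,
\begin{equation}\label{dipole}
[p](x_w-1)\Pi\equiv\frac1{2n}[p]\big([\hat w]-[-\hat w]\big)\Pi,\qquad [v](x_w-1)\mathcal C\equiv[v](x_w-1)\Pi.
\end{equation}

\emph{Long jumps.} Let $v$ be a site which is not a corner, with neighbors $v\pm m$. For $c\in v+\mathcal S_1$ and $m'\in m+\mathcal S_1$, add the jump $\pm m'$ with measure $\epsilon[c]\Pi$, both to $\In$ and to $\Out$. Here $\epsilon$ is small and independent of $n$.

By \eqref{dipole}, the defect is now $\equiv\frac1n\mathcal E\Pi$. The measure $\mathcal E$ is independent of $n$, and is a combination of dipoles $[p]([\hat w]-[-\hat w])$. Since $a$ and $b$ are odd, $\mathcal E$ is invariant under $x\mapsto-x$. So its total first moment vanishes.

We claim that, for suitable numbers $\epsilon_{c,m'}$, the measure
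\[\mathcal E'=\mathcal E-\sum\epsilon_{c,m'}[c]\Delta_{m'}\]
has zero mass and zero first moment in every ball. By duality, consider a function which is affine on each ball and annihilates every $[c]\Delta_{m'}$. Varying $m'$ shows that its linear parts at $v-m$ and $v+m$ agree. Varying $c$ then shows that they agree with the one at $v$. So it has the same linear part on all balls, and it annihilates $\mathcal E$. This proves the claim.

Replace $\epsilon$ by $\epsilon+\epsilon_{c,m'}/n$ in the jumps of $\In$. The defect becomes $\equiv\frac1n\mathcal E'\Pi$. In the ball of $v$, the measure $[-v]\mathcal E'$ is supported on $\mathcal S_3$. It lies in the square of the augmentation ideal of the lattice generated by the $\hat w$, and that ideal is generated by the $\Delta_y$. So it is a combination of measures $[y']\Delta_y$ with $y,y'\in\mathcal S_{I-2}$, provided $I$ is large in terms of $W$. The defect is thus negligible, and we cancel it.

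For $\lambda$ small, all values lie in the required balls. The terms $Tc_3$ and $T^{-1}c_4$, and the jumps, are sums of terms with independent symmetric signs. These lie on finitely many lines, which do not depend on $\kappa$ or $n$. We give each term its own vector $m_i$.
\end{proof}

\subsection{The almost closed form}

Take $U'$ from Proposition~\ref{flex} for these vectors $m_i$. It does not depend on $\kappa$ or $K$, and neither do the constants in the terms $O(\kappa)$ below. Terms $O(1)$ are bounded independently of $K$, and we take $K$ large in terms of $\kappa$.

Take finitely many copies of $U'$, labeled by tuples $(v,u,s^-,s^+)$ in the proportions given by Proposition~\ref{gas}. On each copy, consider the class
\[u+\sum s_i^-\zeta_i^-+\sum s_i^+\zeta_i^+.\]
By sign invariance, its values on the boundary components over $Z^-$ are distributed as $\In$, and those over $Z^+$ as $\Out$. So we can glue each component with value $\Out$ to one with value $\Out+\frac1K(a(v)+b(v'))$. The result is a finite cover $M'\to M$, possibly disconnected.

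Represent the classes by closed forms, chosen linearly and pulled back from $Z$ in the collars. Interpolate with $\chi$ across each collar. Let $h\colon M'\to\RR/2\pi\ZZ$ be the parameter of $v$ on each block, interpolated in the collars through the parameter of $v'$. Then $dh=O(\kappa)$. After adding an exact form, as in the proof of Theorem~\ref{D}, we obtain a 1-form $\Theta$ with
\[\Theta=\omega_{h(\cdot)}+O(\kappa),\qquad K\,d\Theta=\sum_{\text{collars}}d\chi\wedge\big(a(v)+b(v')\big).\]

Let $\delta'$ be an elevation of a core $\delta$. It has bounded length. A homotopy of bounded size takes it into one block if $\delta$ is interior, or into one gluing surface if $\delta$ is peripheral. Let $\varepsilon(\delta')$ be the sign of $v(\delta)$, respectively of $v'(\delta)$. By the definition of $a$ and $b$,
\begin{equation}\label{source}
\sum_{\delta'}\varepsilon(\delta')\,\varsigma_{\delta'}=2\pi K\,d\Theta+d\big(O(1)\big).
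\end{equation}

Call the tube of $\delta'$ \emph{critical} if, on this tube, $h$ comes within a small fixed distance of a wall of $\delta$. Pull back the family of Lemma~\ref{connections} by $h$, but use the model of sign $\varepsilon(\delta')$ in each critical tube. This defines a smooth plane field with connection $(\xi,\nabla)$ on $M'$, whose local geometry is bounded independently of $K$. Outside the critical tubes its curvature is $\Omega=\Omega_{h(\cdot)}+O(\kappa)$. On the other tubes we have $\varepsilon(\delta')=\sign a_h(\delta)$.

By \eqref{exact} and \eqref{source}, $\Omega$ has a primitive $\theta=2\pi K\Theta+O(1)$. We now write $K$ for $2\pi K$, and obtain the following properties.
\begin{enumerate}
\item[(i)] $d\theta=\Omega$ and $\theta/K=\omega_{h(\cdot)}+O(\kappa)$.
\item[(ii)] $\varepsilon(\delta')\int_{\delta'}\theta>0$ for every critical tube.
\item[(iii)] Some critical tube has $\varepsilon(\delta')=1$ and $\int_{\delta'}\theta=O(\kappa)K$.
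\end{enumerate}
Indeed, by Stokes' theorem along the homotopy, $\frac1K\int_{\delta'}\theta$ is, up to $O(1/K)$, the value on $\delta'$ of $u$ or of $\In$. Here we use that the $\zeta_i^\pm$ vanish on the interior curves. This gives (ii). A site adjacent to a wall gives (iii). We keep a component of $M'$ containing such a tube.

\subsection{Proof of Theorem~\ref{A}}

\paragraph{Stopping the rotation on one core.}
The connection $\nabla-\theta\otimes J$ is flat. Add a small closed form to $\theta$ so that its holonomy is finite. Since $\nabla$ has trivial holonomy along the critical cores, the periods of $\theta$ on them lie in $2\pi\QQ$.

Now subtract from $\theta$ the least positive multiple of a fixed representative of $t$ for which one of these periods vanishes. By (iii), the multiple is $O(\kappa)K$, so (i) still holds. It lies in $2\pi\QQ$, so the holonomy is still finite. The inequalities (ii) now hold in the weak sense, with at least one equality.

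In each critical tube, use coordinates in which the model is the positive one. These tubes have bounded length. After adding an exact form of size $O(\kappa)K$ supported in them, we have
\[\theta=\theta_0+K\,df+c\,d\tau\quad\text{on }V^0,\qquad c\geq0,\]
with $c=0$ for at least one tube. Pass to the finite cover which kills the holonomy. There $\xi$ has a unit section $e$ with connection form $\theta$. On $V^0$, it makes an angle $\Phi=Kf+\Phi_0(\tau)$ with $\partial_x$, where $\Phi_0'=c$.

We modify $\Phi_0$ so that
\begin{equation}\label{core}
\Phi_0'\geq0\quad\text{and}\quad\rho_0\Phi_0'+2\sin2\Phi_0>0.
\end{equation}
If $c>2/\rho_0$ there is nothing to do. If $c=0$, take $\Phi_0=\pi/4$. Otherwise, fix a smooth $\pi$-periodic function $F\geq0$ which vanishes near $\pi/4$ and satisfies $\rho_0F(s)\geq-2\sin2s$. Solve $\Phi_0'=c'+F(\Phi_0)$, with $c'\in(0,c]$ chosen so that the mean speed is $c$. In all cases the modification is bounded in the $C^1$ norm. We cut it off inside the tube, which changes $\theta$ by an exact form of size $O(1)$.

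\paragraph{The Anosov flow.}
Let $R$ span $\ker\Omega$, positively transverse to $\xi$. Let $\eta$ be the 1-form with $\eta(R)=\eta(e)=0$ and $\eta(Je)=1$. Then $\eta\wedge d\eta<0$ exactly where $\eta([R,e])>0$. The linearized flow of $R$ and the transport by $\nabla$ differ by a bounded tensor, so
\[\eta([R,e])=\theta(R)+O(1).\]
Fix $\kappa$ small. By (i) and Lemma~\ref{connections}, $\theta(R)$ is at least a constant times $K$ outside the regions $V^0$ of the critical tubes. So $\eta([R,e])>0$ there for $K$ large. On $V^0$, a direct computation gives
\[\eta([R,e])=R\Phi+2\sin2\Phi=\rho_0\Phi_0'+4K(x^2+y^2)+2\sin2\Phi.\]
Since $2|\sin2\Phi-\sin2\Phi_0|\leq4K|f|\leq4K(x^2+y^2)$, this is positive by \eqref{core}. Hence $\eta\wedge d\eta<0$ everywhere.

On $V^0$ we also have $\theta(R)=\rho_0\Phi_0'+(4K+O(1))(x^2+y^2)$. So $\theta(R)>0$ everywhere, except on the cores with $c=0$. In those tubes, add to $\theta$ the form $\epsilon\,d\tau$, cut off outside $V^0$. For $\epsilon$ small, the result $\alpha$ is a positive contact form. The kernel of $d\alpha$ is $C^1$-close to $R$, and equal to $R$ on $V^0$. Redefine $\eta$ using that kernel. By Lemma~\ref{criterion}, $\ker\alpha\cap\ker\eta$ is spanned by an Anosov vector field $X$.

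\paragraph{The flow is not $\RR$-covered.}
Work in the region $V^0$ of a tube with $c=0$. There $\alpha$, $\eta$ and $X$ are $\tau$-invariant, and $\Phi=\pi/4+Kf$. The functions
\[A=\alpha(\partial_\tau)=2xy+\epsilon,\qquad B=\eta(\partial_\tau)=\frac2{\rho_0}(x\sin\Phi+y\cos\Phi)\]
satisfy \eqref{cocycle} along $X$. So $X$ is transverse to $\{A=0\}$ where $B\neq0$, and to $\{B=0\}$ where $A\neq0$.

A common zero of $A$ and $B$ in the disc is a periodic orbit, parallel to the core. At such a point, $dA$ and $dB$ are non-zero multiples of $\iota_Xd\alpha$ and $\iota_Xd\eta$. So $(A,B)$ are local coordinates. By \eqref{cocycle}, the unstable direction lies in $AB>0$ and the stable direction lies in $AB<0$. Thus the two coordinate axes lie in adjacent quadrants.

The function $B$ vanishes on the line $y=-x$. This line meets the hyperbola $A=0$ in two points $\pm P$, and $A>0$ between them. So $[-P,P]\times S^1$ is a Birkhoff annulus. Along the branch of the hyperbola through $P$, the function $B$ is a positive multiple of $\sin(\Phi+\arg(x+iy))$. It therefore has a number of zeros at least proportional to $K$. The arc from $P$ to the next zero gives a second Birkhoff annulus.

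The two annuli leave the orbit $P\times S^1$ through adjacent quadrants. So the flow is not $\RR$-covered, and it is quasigeodesic by \cite{Fe3}.

Finally, its invariant $\nu$ is finite, and at least proportional to $K$. Choose $n$ values of $K$ which give distinct values of $\nu$, and lift the flows to a common finite cover. \qed

\subsection{Proof of Theorem~\ref{B}}

A finite index subgroup of $\Gamma$ lies in the norm one group of an order $\mathcal O$ in a quaternion algebra over an imaginary quadratic field. The order is a lattice in $M_2(\CC)=\CC^2\oplus\CC^2$, preserved by left multiplication. Apply Theorem~\ref{A} to the corresponding cover. Lift the flow by parallel transport to the flat bundle with fiber $M_2(\CC)/\mathcal O$.

A point of $\HH^3$ defines a Hermitian norm on $\CC^2$. For a fixed vector, the logarithm of this norm is half a Busemann function, centered at the line of that vector in $\partial\HH^3=\CC P^1$. The orbits are uniformly quasigeodesic. So the line of the forward endpoint of an orbit is contracted exponentially, and the line of the backward endpoint is expanded exponentially. These lines vary continuously, so the flow is fiberwise Anosov. The flat connection splits the tangent bundle invariantly, so the flow is Anosov. \qed

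\section{On the walls of the Thurston norm}\label{walls}

We prove Theorem~\ref{C}. Agol's argument climbs the tower \eqref{rfrs} and cuts the guts of a class whenever their homology becomes visible. It terminates because, until that moment, the guts lift homeomorphically. Along a line of classes, the guts at a wall unwrap cyclically instead. We control them by their width in the direction $t$, and by their symmetry.

\subsection{Polytopes of sutured manifolds}

Our sutured manifolds are taut \cite{Ga}. Apart from the doubles in Lemma~\ref{full}, they are obtained from $M$ by finite covers and taut decompositions.

For a connected one $G$, let $P(G)\subset H_1(G;\RR)$ be the polytope of the universal $L^2$-torsion of $(G,R_+)$ \cite{FL,Du}. It is integral and defined up to translation. It is a genuine polytope rather than a formal difference. When $R_\pm\neq\emptyset$, this follows from Kielak's theorem on determinants of square matrices \cite{Ki}, since the pair has a handle decomposition with only 1-handles and 2-handles. We use the following facts.
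\begin{enumerate}
\item[(P1)] For a hyperbolic manifold of finite volume, $2P$ is the dual unit ball of the Thurston norm \cite{FL}.
\item[(P2)] After a taut decomposition along a surface dual to $u$, the images of the polytopes of the components add up to the face of $P(G)$ exposed by $u$ \cite[Theorem 1.3]{Du}. Every non-zero integral class is dual to such a surface \cite{Ga,Sc}. Decompositions along horizontal surfaces, product annuli and product discs do not change the polytope.
\item[(P3)] The width of $P(G)$ in the direction $u$ is a twisted $L^2$-Euler characteristic, so it is multiplied by the degree in finite covers \cite{FL,Du}. By duality, exchanging $R_+$ and $R_-$ does not change widths.
\item[(P4)] Gabai's complexity takes values in a well-ordered set. It does not increase on any component under a taut decomposition, and it decreases if the surface is homologically non-trivial \cite[Section 3]{FK}.
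\end{enumerate}
The polytope of a product is a point, and that of any other sutured solid torus is a non-trivial segment.

If two classes expose the same face of $P(G)$, so do their pullbacks to a finite cover. Indeed by (P2) and (P3), their difference is constant on the face exposed by each rational class between them. So we may speak of the face \emph{over} a given face.

Call $G$ \emph{rigid} if $\pi_1G$ is not cyclic, $\partial G\neq\emptyset$, $G$ is not a product, and $G$ has no essential product annulus, product disc or horizontal surface. A \emph{piece} is a rigid sutured manifold, or a solid torus which is not a product. Every $G$ with boundary decomposes into pieces and products, along horizontal surfaces and product annuli and discs \cite{AZ}. We always discard the products.

\begin{lemma}\label{full}
Let $G$ be rigid. Then $P(G)$ has non-empty interior, and every regular cover of $G$ of 2-power degree is rigid.
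\end{lemma}

\begin{proof}
There is no essential annulus with both ends on $R_+$, or both ends on $R_-$. Indeed surgery along it would give a horizontal surface cutting off a non-product solid torus \cite[Section 3]{AZ}. So the double $DG$ along $R_+\cup R_-$ is hyperbolic.

In the sense of Agol and Zhang, the guts of the class $[R_+]$ in $DG$ are the two copies of $G$. By \cite[Theorem 1.3]{AZ}, a class in the span of the open Thurston cone of $[R_+]$ vanishes on these guts. The boundary hypothesis of that theorem holds, as $[R_+]$ is non-zero on each boundary torus. If $u\in H^1(G)$ is constant on $P(G)$, then by (P1)--(P3) its double lies in that span. So $u=0$.

For the second claim, it is enough to treat a double cover $G'$, with involution $\sigma$. Since $DG'$ is hyperbolic, $G'$ has no essential product annulus or disc. Let $F\subset G'$ be horizontal. Using least area surfaces, we may assume that $F=\sigma F$, or that $F$ and $\sigma F$ meet essentially.

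Their oriented sum is invariant and norm-minimizing, so it descends to a union of horizontal surfaces of $G$. These are parallel to $R_\pm$. So one complementary region of the sum is a copy of $G'$. The double curves give product annuli and discs in that region, which must be inessential. Hence $\pi_1G'$ is carried by one component of $G'\setminus F$, and $F$ is parallel to $R_+$ or to $R_-$.
\end{proof}

\subsection{Climbing the tower}

Pass to a cover with $b_1\geq2$ which has a tower \eqref{rfrs}, with manifolds $M_i$. Perturb $\beta_0$ to a generic rational class. Define $\beta_{i+1}=\beta_i+\epsilon_iu_{i+1}$, with $u_{i+1}\in H^1(M_{i+1};\QQ)$ generic and $\epsilon_i$ very small.

The classes $\beta_i+st$ expose an edge path in $P(M_i)$, along which $t$ is strictly monotone. Inside the face over one of its edges, the next path is the one exposed by the classes $u_{i+1}+st$.

For a piece $G$ at level $i$, let $P_i(G)$ be the image of $P(G)$ in $H_1(M_i;\RR)$. By Lemma~\ref{full}, its dimension is the rank of $H_1(G)\to H_1(M_i;\RR)$. We call it the \emph{rank} of $G$. A family of pieces \emph{carries} a face if, in every finite cover, the polytopes of all their elevations add up to the face over it. By (P2), every face of $P(M_i)$ or of $P_i(G)$ is carried by a family. Call a piece \emph{terminal} if it is a solid torus on which $t\neq0$.

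\begin{proposition}\label{terminate}
For some $i$, every edge of the path in $P(M_i)$ is carried by terminal pieces.
\end{proposition}

\begin{proof}
We construct carrying families level by level. Each piece has rank zero, or has rank one with $t\neq0$. By \eqref{rfrs}, its elevations to the next level are homeomorphic lifts in the first case, and cyclic covers along $t$ in the second. Each piece is recorded as an elevation of a piece of the same or of an earlier level, called its \emph{base}. At level zero, each piece is its own base.

Let $G'$ be an elevation to level $i+1$ of a piece $G$, with base $G_b$. It is a piece, by Lemma~\ref{full}. The classes $u_{i+1}+st$ expose an edge path in $P_{i+1}(G')$. The deck group $D$ of $G'\to G_b$ acts on $M_{i+1}$, preserves $t$, and permutes the faces of $P_{i+1}(G')$. For each vertex or edge $F$ of that path, we choose a family carrying $F$ as follows.
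\begin{itemize}
\item If $F=P_{i+1}(G')$, keep $G'$ and its base.
\item If $F$ is proper and $D$-invariant, average over $D$ a rational class exposing it. The average still exposes $F$, and on $G'$ it is the pullback of a non-zero class of $G_b$. Decompose $G_b$ along that class, and then into pieces. These are the new bases, and we take their elevations in $G'$. By (P4), the complexity of the base decreases.
\item Otherwise, decompose $G'$ itself, and let each resulting piece be its own base. Call this a \emph{reset}.
\end{itemize}
The pieces so obtained are the children of $G$. Together they provide carrying families for the edges at level $i+1$. The children of a terminal piece which occur in these families are terminal. By K\"onig's lemma, it suffices to rule out an infinite branch $(G_j)$ of non-terminal pieces.

\emph{Finitely many resets are impossible.} If there are finitely many resets, then by (P4) the first case eventually always applies. The $G_j$ are then elevations of one piece $G$, and have rank at most one at every level. By \eqref{rfrs}, the kernel of $t$ on $\pi_1G$ lies in every $\Gamma_j$. So $t$ is injective on $\pi_1G$, and $G$ is terminal.

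\emph{Rank zero.} If some $G_j$ has rank zero, so have all later ones. After one reset $D$ is trivial forever, so there is no further reset. Thus a piece of rank zero has only finitely many descendants.

\emph{Rank one.} Otherwise, let $\mathrm w(G_j)$ be the width of $P(G_j)$ in the direction $t$, divided by the positive generator of $t(\pi_1G_j)$. It is a positive integer, unchanged by cyclic covers along $t$. The widths of the children lying in one elevation $G'$ add up to the width of $G'$. So $\mathrm w(G_j)$ does not increase, and it is constant from some level $i$ on. For $j\geq i$, the path in the polytope of the relevant elevation $G'_j$ is then a single edge.

Carry the top vertex of $P_i(G_i)$, where $t$ is maximal, by pieces of rank zero. Run the same procedure on them. By the previous case, they have no descendants beyond some level. So for $j$ large the following holds in every finite cover of $M_j$: in the sum of the polytopes of the elevations of $G_i$, the face exposed lexicographically by $(t,u_{i+1},\dots,u_j)$ is a point.

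The top vertex of the single edge for $G'_l$ is exposed by $(t,u_{l+1})$. By induction on $l$, the point above has as a summand the face exposed by $(t,u_{l+1},\dots,u_j)$ for the elevations of $G_l$. Taking $l=j$, we find that $t$ has a unique maximum on $P_{j+1}(G'_j)$. In the same way it has a unique minimum.

The single edge joins these two points, so it is $D$-invariant. Hence there are only finitely many resets, which is impossible.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}

Take the level given by Proposition~\ref{terminate}, rename it $M$, and put $\beta=\beta_i$. Let $L_0$ be the set of core curves of the terminal pieces.

\paragraph{The vertices are fibered.}
In every finite cover, the face over an edge of the path is a sum of segments on which $t$ is not constant. So the face over a vertex of the path is a point. A rational class exposing that vertex therefore lies in a top-dimensional open cone in every cover. By Agol's theorem it is virtually fibered, hence fibered.

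\paragraph{The guts at an edge are solid tori.}
Let $\beta+st$ expose an edge. Take a maximal family $\Sigma$ of disjoint, non-parallel, norm-minimizing surfaces in the corresponding primitive class. The complement of $\Sigma$ is a union of products, the \emph{windows}, and of pieces. Each component of the complement contains at most one piece \cite[Section 3]{AZ}. These pieces carry the edge.

Let $G$ be one of them, and $G'$ an elevation of $G$ in the tower. Call a curve in $G'$ \emph{special} if it is the core curve of a solid torus piece obtained from $G'$ by taut decompositions. The special curves span $H_1(G';\QQ)$, by induction on the complexity. Indeed, for a rigid piece the polytope has full dimension, at least two, and each of its edges is carried by pieces of lower complexity.

A special curve $\gamma$ has a power conjugate to a power of a curve of $L_0$. Otherwise Lemma~\ref{sep} gives, in some cover, a class vanishing on all elevations of $L_0$ and on no elevation of $\gamma$. That class is constant on the face over the edge, although this face contains a segment parallel to an elevation of $\gamma$.

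Since $\pi_1G$ is quasiconvex, only finitely many conjugacy classes of maximal cyclic subgroups of $\pi_1G$ arise in this way. So $b_1(G')$ is at most the number of elevations of finitely many fixed curves. This number is $o(d)$, where $d$ is the degree of $G'\to G$. On the other hand $b_1(G')\geq-d\,\chi(G)$. So $\chi(G)=0$, and $G$ is a solid torus. Its core curve is special, so $t$ is non-zero on it.

\paragraph{The saddle form.}
The base of every window has negative Euler characteristic. Indeed an annular window would be glued to one solid torus along two essential annuli, giving $\ZZ^2$ in $\Gamma$.

Each solid torus is the mapping torus of a rotation of
\[\{w\in\CC:\ |\mathrm{Re}\,w^k|\leq1,\ |\mathrm{Im}\,w^k|\leq1\},\qquad k\geq2,\]
with $R_\pm=\{\mathrm{Re}\,w^k=\pm1\}$. Take the function $\mathrm{Re}\,w^k$ there, and the interval coordinate on the windows. Its differential is a closed form on $M$, representing a positive multiple of $\beta+st$.

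By separability, pass to a finite cover in which the rotations are trivial, for all edges at once. Perturb $w^k$ near the origin into a polynomial with simple critical points, whose critical values have distinct real parts. The zeros of the form are now circles of non-degenerate saddles. Every leaf in their complement is a union of annuli and of at least one cover of the base of a window. After rescaling, this is the required saddle form. \qed

\begin{thebibliography}{BBMY}\small
\bibitem[Ag08]{Ag1} I. Agol, Criteria for virtual fibering, J. Topol. 1 (2008).
\bibitem[Ag13]{Ag2} I. Agol, The virtual Haken conjecture, Doc. Math. 18 (2013).
\bibitem[AGM]{AGM} I. Agol, D. Groves, J. Manning, An alternate proof of Wise's malnormal special quotient theorem, Forum Math. Pi 4 (2016).
\bibitem[AZ]{AZ} I. Agol, Y. Zhang, Guts in sutured decompositions and the Thurston norm, arXiv:2203.12095.
\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, \emph{3-manifold groups}, EMS, 2015.
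\bibitem[Ba95a]{Ba1} T. Barbot, Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles, Ergodic Theory Dynam. Systems 15 (1995).
\bibitem[Ba95b]{Ba2} T. Barbot, Mise en position optimale de tores par rapport \`a un flot d'Anosov, Comment. Math. Helv. 70 (1995).
\bibitem[BBGR]{BBGR} T. Barthelm\'e, C. Bonatti, A. Gogolev, F. Rodriguez Hertz, Anomalous Anosov flows revisited, arXiv:1712.07755.
\bibitem[BST]{BST} T. Barthelm\'e, F. Salmoiraghi, C. C. Tsang, There is only one transitive Anosov flow, arXiv:2611.00977.
\bibitem[BBMY]{BBMY} F. B\'eguin, C. Bonatti, B. Ma, B. Yu, Construction of Anosov flows on fibered hyperbolic 3-manifolds, arXiv:2603.06105.
\bibitem[BI]{BI} C. Bonatti, I. Iakovoglou, Anosov flows on 3-manifolds: the result on their foliations of Goodman--Fried surgeries, Ergodic Theory Dynam. Systems 43 (2023).
\bibitem[Ca]{Ca} D. Calegari, Universal circles for quasigeodesic flows, Geom. Topol. 10 (2006).
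\bibitem[CLR]{CLR} D. Cooper, D. Long, A. Reid, Bundles and finite foliations, Invent. Math. 118 (1994).
\bibitem[Du]{Du} J. Duan, Universal $L^2$-torsion and sutured decomposition for 3-manifolds, arXiv:2512.01305.
\bibitem[Fe94]{Fe1} S. Fenley, Anosov flows in 3-manifolds, Ann. of Math. 139 (1994).
\bibitem[Fe99]{Fe2} S. Fenley, Surfaces transverse to pseudo-Anosov flows and virtual fibers in 3-manifolds, Topology 38 (1999).
\bibitem[Fe22]{Fe3} S. Fenley, Non $\RR$-covered Anosov flows in hyperbolic 3-manifolds are quasigeodesic, arXiv:2210.09238.
\bibitem[Fr]{Fr} D. Fried, Fibrations over $S^1$ with pseudo-Anosov monodromy, Ast\'erisque 66--67 (1979).
\bibitem[FK]{FK} S. Friedl, T. Kitayama, The virtual fibering theorem for 3-manifolds, Enseign. Math. 60 (2014).
\bibitem[FL]{FL} S. Friedl, W. L\"uck, Universal $L^2$-torsion, polytopes and applications to 3-manifolds, Proc. Lond. Math. Soc. 114 (2017); $L^2$-Euler characteristics and the Thurston norm, ibid. 118 (2019).
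\bibitem[Ga]{Ga} D. Gabai, Foliations and the topology of 3-manifolds, J. Differential Geom. 18 (1983).
\bibitem[Gi]{Gi} R. Gitik, Ping-pong on negatively curved groups, J. Algebra 217 (1999).
\bibitem[GMRS]{GMRS} R. Gitik, M. Mitra, E. Rips, M. Sageev, Widths of subgroups, Trans. Amer. Math. Soc. 350 (1998).
\bibitem[HW]{HW} F. Haglund, D. Wise, Special cube complexes, Geom. Funct. Anal. 17 (2008).
\bibitem[Ho]{Ho} S. Hozoori, Symplectic geometry of Anosov flows in dimension three and bi-contact topology, Adv. Math. 450 (2024).
\bibitem[Ki]{Ki} D. Kielak, The Bieri--Neumann--Strebel invariants via Newton polytopes, Invent. Math. 219 (2020).
\bibitem[LB]{LB} F. Laudenbach, S. Blank, Isotopie de formes ferm\'ees en dimension trois, Invent. Math. 54 (1979).
\bibitem[Ma]{Ma} T. Marty, Skewed Anosov flows are orbit equivalent to Reeb-Anosov flows in dimension 3, arXiv:2301.00842.
\bibitem[Mi]{Mi} A. Minasyan, Separable subsets of GFERF negatively curved groups, J. Algebra 304 (2006).
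\bibitem[Mo]{Mo} L. Mosher, Surfaces and branched surfaces transverse to pseudo-Anosov flows on 3-manifolds, J. Differential Geom. 34 (1991).
\bibitem[PS]{PS} T. Pinsky, F. Salmoiraghi, New Anosov flows via bicontact structures, arXiv:2603.22250.
\bibitem[Sc]{Sc} M. Scharlemann, Sutured manifolds and generalized Thurston norms, J. Differential Geom. 29 (1989).
\bibitem[Sh]{Sh} S. Shepherd, Imitator homomorphisms for special cube complexes, arXiv:2107.10925.
\bibitem[Su]{Su} D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, Invent. Math. 36 (1976).
\bibitem[Th]{Th} W. Thurston, A norm for the homology of 3-manifolds, Mem. Amer. Math. Soc. 59 (1986).
\bibitem[WZ]{WZ} H. Wilton, P. Zalesskii, Distinguishing geometries using finite quotients, Geom. Topol. 21 (2017).
\bibitem[Wi]{Wi} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, 2021.
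\bibitem[Zh]{Zh} D. Zhang, Tomter's example revisited, arXiv:2608.11097.
\end{thebibliography}

\end{document}
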